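# Invisible nonlinear waves: geometric control implies neither stabilization nor synchronization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a region with strictly convex boundary in a compact Riemannian manifold of dimension at least two. We construct a smooth, increasing, globally Lipschitz nonlinearity $f(x,u)$ and a nonzero time-periodic solution of $\Box u+f(x,u)=0$ that vanishes on $K$ for all time. Hence the geometric control condition does not imply unique continuation, energy decay, gradient structure or synchronization for autonomous semilinear waves. The same method shows that Holmgren's uniqueness theorem fails for $\Box u+u^5=0$. On flat two-dimensional tori we find the exact condition that must be added to geometric control.

## 1. Introduction

Chueshov [C] proved that two identical damped semilinear wave equations synchronize exponentially when they are coupled strongly enough. He then asked how small a coupling would suffice. His theory assumes that the total damping is strictly positive, which makes the system gradient.

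Suppose instead that damping and coupling act only on an open set $\omega$. The natural hypothesis is the *geometric control condition* (GCC): every generalized geodesic of some fixed length meets $\omega$. For linear waves, GCC gives exponential decay [RT, BLR]. The nonlinear theory depends on the following question, where $\Box=\partial_t^2-\Delta$.

> Can a nonstationary solution of $\Box u+f(x,u)=0$ stay at rest forever on a set satisfying GCC?

### Previous results

Dehman, Lebeau and Zuazua [DLZ] proved nonlinear stabilization under stronger geometric assumptions. Joly and Laurent [JL1] showed that GCC suffices when $f$ is analytic in $u$, or generic. They also proved that the flow is gradient for smooth $f(x,u)$ analytic in $u$. Laurent and Loyola [LL1] obtained unique continuation in the GCC time, again for analytic $f$. Without analyticity, stabilization is known when there is a pseudoconvex foliation [JL2]. The general problem under GCC is described as unsolved in [AKL].

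The known counterexamples for scalar waves are linear. Alinhac and Baouendi [AB] gave local ones for $\Box+V(t,x)$, and Liao, Lü and Zhang [LLZ] recently gave a global one under GCC. These constructions choose the time-dependent potential to fit the solution, so they do not give an autonomous equation.

There is also a local question: does Holmgren's theorem hold for a wave equation with analytic nonlinearity? Métivier [M] disproved the nonlinear Holmgren theorem in general. As [LL2, §2.1] points out, his examples are not wave operators, and no positive result is known beyond scalar first-order equations.

### New results

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d\ge2$. If $\partial M\ne\emptyset$, impose Dirichlet or Neumann conditions. Call $f\in C^\infty(M\times\mathbb R)$ **admissible** if
$$f(x,0)=0,\qquad 1\le\partial_uf\le C.$$
Then $0$ is the only equilibrium.

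An **obstacle** is a nonempty compact smooth domain $K\ne M$ in the interior of $M$, possibly disconnected, with strictly convex boundary. This means that the signed distance $r$ to $\partial K$, positive outside $K$, satisfies $\nabla^2r>0$ on $T\partial K$. No boundary condition is imposed on $\partial K$.

**Theorem 1.** *For every obstacle $K$ there are an admissible $f$, linear in $u$ for large $|u|$, and a real, smooth, time-periodic solution of*
$$\Box u+f(x,u)=0\quad\text{on }\mathbb R\times M \tag{1}$$
*such that $u=0$ on $\mathbb R\times K$ and $\mathbb R\times\partial K\subset\operatorname{supp}u$.*

**Corollary 2.** *Let $M$ be any closed manifold with $d\ge2$, or a suitable bounded Dirichlet domain in $\mathbb R^d$ with $d\ge3$. There are an admissible $f$ and a smooth $\gamma\ge0$, with $\{\gamma>0\}$ satisfying GCC, such that the following hold.*

*(i) The equation*
$$\Box u+\gamma(x)u_t+f(x,u)=0 \tag{2}$$
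*has a nonstationary periodic solution. Thus the energy need not decay, and there is no strict Lyapunov function.*

*(ii) For all $\alpha,\varkappa\ge0$, the localized version of Chueshov's system,*
$$\begin{aligned}\Box u+\gamma u_t+\alpha\gamma(u_t-v_t)+\varkappa\gamma(u-v)+f(x,u)&=0,\\ \Box v+\gamma v_t+\alpha\gamma(v_t-u_t)+\varkappa\gamma(v-u)+f(x,v)&=0,\end{aligned}$$
*has a solution for which $u-v$ is periodic and nonzero.*

**Theorem 3 (failure of Holmgren's theorem).** *Let $d\ge3$ and let $K\subset\mathbb R^d$ be a smooth compact convex body of positive curvature, such as a ball. There are a neighbourhood $\mathcal O$ of $K$ and a real, smooth, time-periodic solution of*
$$\Box u+u^5=0\quad\text{on }\mathbb R\times\mathcal O$$
*such that $u=0$ on $\mathbb R\times K$ and $\mathbb R\times\partial K\subset\operatorname{supp}u$.*

**Theorem 4 (the exact condition on flat tori).** *Let $M$ be a flat two-dimensional torus, and let $Z\subset M$ be a compact set meeting every complete geodesic. The following are equivalent.*

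*(a) For every admissible $f$, two finite-energy solutions of (1) that agree on $\mathbb R\times\omega$ for some open $\omega\supset Z$ are equal.*

*(b) For every admissible $f$ and every smooth $\gamma\ge0$ positive on $Z$, all finite-energy solutions of (2) tend to $0$ in $H^1\times L^2$.*

*(c) $Z$ is not contained in the interior of an obstacle.*

The nonlinearity in Theorem 1 depends on $x$, as in the attractor theorem of [JL1] and in [JL2]. The global question for $f=f(u)$ is not settled here. Theorem 3 has no $x$-dependence, but it is local in space.

### The idea

We divide a collar of $K$ into dyadic layers. By convexity, a source in one layer can be moved to the next layer inward with a gain of one derivative.

In each layer we place tiny high-frequency beams that pass by $K$ without touching it. Their nonlinear interaction produces prescribed averages over small space-time cells. This cancels the source up to an error that is small in $H^{-1}$. The error is moved inward and cancelled again, and it disappears in the limit.

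Beams accumulating at a hypersurface go back to [AB]. Cancelling errors by averaged products of oscillations is the idea behind Nash iteration and convex integration. The cell averages are functionals of small completeness defect, as used in [C]. The linear step combines a Morawetz multiplier with the usual duality between observation and control.

## 2. Setting

**Geometry.** Since $\nabla^2e^r=e^r(dr\otimes dr+\nabla^2r)$, the function $e^r$ is strictly convex near $\partial K$.

Take $x_*$ near $\partial K$ and a unit vector $e\perp\nabla r(x_*)$. Let $(\varphi,y)$ be Fermi coordinates, centred at $x_*$, for the hypersurface $\exp_{x_*}(e^\perp)$. Thus $\nabla\varphi=\partial_\varphi$ has length one. These coordinates exist for $|\varphi|,|y|\le\varrho$, with $\varrho$ and all derivative bounds independent of $(x_*,e)$. Along the central geodesic $y=0$,
$$e^r\ge e^{r(x_*)}+c\varphi^2. \tag{3}$$

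Fix $r_0>0$ so small that all this holds near the closure of $\mathcal C=\{|r|<4r_0\}$. We also require $r>3r_0$ at both ends of the central geodesic whenever $r(x_*)\ge0$. Fix a smooth cutoff $\theta$ equal to $1$ on $\{r\le r_0\}$ and supported in $\{r<2r_0\}$.

Let $\lambda=2^{k_0}$, where $k_0$ is a large integer. We treat two cases together.

**Case A (Theorem 1).** Choose a smooth $\Phi_0$, positive in the interior of $M$, that solves the transport equation
$$2\nabla r\cdot\nabla\Phi_0+(\Delta r)\Phi_0=0\quad\text{on }\mathcal C.$$
Near $\partial M$, let $\Phi_0$ be the first eigenfunction for the chosen boundary condition. Then $q=\Delta\Phi_0/\Phi_0$ is smooth on $M$.

Extend $r|_{\mathcal C}$ to a smooth function $\tilde r$ that is constant near $\partial M$. Put
$$\Phi=e^{\lambda(\tilde r-r_0/2)}\Phi_0,\qquad V=\lambda^2+\Delta\Phi/\Phi,\qquad P=\Box+V.$$
Then $P(\Phi\cos\lambda t)=0$. The potential $V$ is smooth, $V\ge\lambda^2-C\lambda$ on $M$, and $V=2\lambda^2+q$ on $\mathcal C$.

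Call a function *symmetric* if it is even and $2\pi/\lambda$-periodic in $t$. The quotient of the time axis by these symmetries is $I=[0,\pi/\lambda]$.

**Case B (Theorem 3).** Embed $K$ in a large flat torus $M$. Put $P=\Box$ and $V=q=0$. Now *symmetric* means $2\pi/\lambda$-periodic in $t$, and $I=\mathbb R/(2\pi/\lambda)\mathbb Z$.

**Notation.** Space-time norms are taken on $(\mathbb R/2\pi\mathbb Z)\times M$, and $H^{-1}$ is the dual of $H^1$. Unmarked norms are $L^2$ norms. For $k\ge k_0$, put
$$\delta_k=2^{-k},\qquad \ell_k=\delta_k^{10},$$
$$\Omega_k=\{\delta_k\le r\le2r_0\},\qquad \Lambda_k=\{1.2\delta_k\le r\le1.4\delta_k\}.$$
Constants never depend on $k$ or $k_0$. We write $X\preceq Y$ for $X\le\delta_k^{-C}Y$, where the exponent $C$ may depend on the number of derivatives being estimated.

## 3. Moving a source inward

On functions of time frequency $n\in\{0,\lambda,2\lambda,\dots\}$, the operator $P$ acts in $\mathcal C$ as
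$$L=-\Delta+q-\kappa,$$
where $\kappa=n^2-2\lambda^2$ in Case A and $\kappa=n^2$ in Case B. Put $\nu=(1+|\kappa|)^{1/2}$. Then
$$c(1+n)\le\nu\le C\lambda(1+n), \tag{4}$$
and either $\nu\ge\lambda$, or $L=-\Delta$ and $\nu=1$.

**Lemma 5.** *Let $\vartheta(r)\in[0,1]$ be smooth and nondecreasing, with $|\vartheta^{(i)}|\le CD^i$ for $i\le3$, where $D\ge1$. For real $\psi\in C_c^\infty(\mathcal C)$,*
$$\|\nabla(\vartheta\psi)\|+\nu\|\vartheta\psi\|\le C\|\vartheta L\psi\|+CD^{3/2}\|\psi\|, \tag{5}$$
$$\nu\|\psi\|\le C\|L\psi\|. \tag{6}$$

*Proof.* Define $\Psi(r)$ by $\Psi'=e^r\vartheta^2$. Then
$$\nabla^2\Psi=\vartheta^2\nabla^2e^r+2e^r\vartheta\vartheta'\,dr\otimes dr\ge c\vartheta^2.$$
Also $|\nabla\Psi|\le C\vartheta^2$, $|\Delta\Psi|\le CD\vartheta$ and $|\Delta^2\Psi|\le CD^3$. Integration by parts gives
$$\int(-\Delta\psi-\kappa\psi)(2\nabla\Psi\cdot\nabla\psi+\psi\Delta\Psi)=2\int\nabla^2\Psi(\nabla\psi,\nabla\psi)-\frac12\int\psi^2\Delta^2\Psi.$$
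By Young's inequality,
$$\|\vartheta\nabla\psi\|^2\le C\|\vartheta L\psi\|^2+CD^3\|\psi\|^2.$$
The identity
$$\int\vartheta^2\psi L\psi=\|\vartheta\nabla\psi\|^2-\frac12\int\psi^2\Delta(\vartheta^2)+\int(q-\kappa)\vartheta^2\psi^2$$
gives the same bound for $|\kappa|\,\|\vartheta\psi\|^2$. This proves (5).

If $\nu\ge\lambda$, take $\vartheta=1$ and $D=1$, and absorb the last term to get (6). If $L=-\Delta$, then (6) follows from Poincaré's inequality. ∎

**Lemma 6.** *For $k>k_0$ there are linear maps $S_k,R_k$, defined on smooth symmetric functions $F$ supported in $\Omega_{k-1}$, with the following properties. The functions $S_kF$ and $R_kF$ are smooth, symmetric, and supported in $\Omega_k$ and $\Lambda_k$ respectively. Moreover,*
$$PS_kF=F-R_kF\quad\text{in }\{r<r_0\}, \tag{7}$$
$$\|R_kF\|\le C\delta_k^{-4}\|F\|_{H^{-1}}, \tag{8}$$
$$\|S_kF\|_{H^{s+1}}+\|R_kF\|_{H^{s+1}}\preceq\|F\|_{H^s}\qquad(s=0,1,\dots). \tag{9}$$

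*Proof.* Write $\delta=\delta_k$. We treat each Fourier term $F_n(x)\cos nt$ separately, and likewise the sine terms in Case B. Let $|F_n|_*$ be the norm dual to $(\|\nabla\psi\|^2+(1+n^2)\|\psi\|^2)^{1/2}$. Then $\sum|F_n|_*^2\asymp\|F\|_{H^{-1}}^2$.

In Lemma 5, take $\vartheta=0$ for $r\le1.6\delta$, $\vartheta=1$ for $r\ge2\delta$, and $D=\delta^{-1}$. Put $W=\vartheta+\delta^{-2}\nu^{-1}$. Since $\vartheta=1$ on $\operatorname{supp}F_n$, (4)–(6) give
$$|\langle F_n,\psi\rangle|=|\langle F_n,\vartheta\psi\rangle|\le C|F_n|_*\|WL\psi\|,\qquad\psi\in C_c^\infty(\mathcal C).$$
Apply the Riesz theorem in the $L^2$ closure of $\{WL\psi\}$, and multiply the representing function by $W$. We obtain $w_n$, linear in $F_n$, with $Lw_n=F_n$ in $\mathcal C$ and $\|w_n/W\|\le C|F_n|_*$. Thus
$$\|w_n\|\le C\delta^{-2}|F_n|_*,\qquad \|w_n\|_{L^2(r<1.6\delta)}\le C\delta^{-2}\nu^{-1}|F_n|_*.$$

Let $\zeta(r)$ be a cutoff on scale $\delta$, equal to $0$ for $r\le1.2\delta$ and to $1$ for $r\ge1.4\delta$. Define the Fourier coefficients of $S_kF$ and $R_kF$ to be $\theta\zeta w_n$ and $[\Delta,\zeta]w_n$. The support statements and (7) follow.

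Since $Lw_n=0$ for $r<2\delta$, interior elliptic estimates give
$$\|w_n\|_{H^i(\Lambda_k)}\le C_i(\nu/\delta)^i\,\delta^{-2}\nu^{-1}|F_n|_*. \tag{10}$$
The cases $i=0,1$ give (8).

For (9), put $\|\psi\|_{s,\nu}=\sum_{i\le s}\nu^{s-i}\|\psi\|_{H^i}$. By (4) and $\lambda\le\delta^{-1}$, we have $|F_n|_*\preceq\nu^{-1}\|F_n\|$. So (10) gives
$$\|[\Delta,\zeta]w_n\|_{s+1,\nu}\preceq\nu^s\|F_n\|.$$
Interior estimates on fixed nested collars give
$$\|\theta\zeta w_n\|_{s+1,\nu}\preceq\nu^{s+1}\|w_n\|+\|F_n\|_{s,\nu}\preceq\|F_n\|_{s,\nu}.$$
Now square, sum over $n$, and use (4). ∎

## 4. Beams

Put $Q=8d+16$. Fix a smooth even $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$.

A *beam of level* $k>k_0$ is specified by:

- a centre $(t_*,x_*)\in I\times\Lambda_k$;
- a unit vector $e\perp\nabla r(x_*)$;
- a frequency $\mu\in\lambda\mathbb N$ with $\ell_k^{-Q}\le\mu\le\ell_k^{-2Q}$.

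Write $\ell=\ell_k$. In the Fermi coordinates of §2,
$$P(e^{i\mu(\varphi-t)}A)=e^{i\mu(\varphi-t)}(PA-i\mu\mathcal TA),\qquad \mathcal T=2\partial_t+2\partial_\varphi+\Delta\varphi.$$
Let $\eta(t)=\sum\chi((t-t')/\ell)$, summed over the points $t'\in\mathbb R$ above $t_*\in I$. The nonnegative function
$$A^0=\eta(t-\varphi)\,\chi(|y|/\ell)\exp\Big(-\frac12\int_0^\varphi(\Delta\varphi)(\varphi',y)\,d\varphi'\Big)$$
solves $\mathcal TA^0=0$. Define $A^{m+1}$ by $\mathcal TA^{m+1}=PA^m$, with $A^{m+1}=0$ on $\varphi=0$.

These functions are $2\pi/\lambda$-periodic in $t$ and supported in $|y|\le\ell$. Since $\|V\|_{C^s}\le C_s\ell^{-2}$, integration along the rays gives
$$\|A^m\|_{C^s}\le C_{m,s}\ell^{-2m-s}.$$
The constants are independent of the beam, of $k$ and of $k_0$.

Choose nondecreasing integers $0\le p_k\le k$ tending to infinity so slowly that $C_{m,s}\le2^k$ whenever $1\le m\le p_k$ and $s\le p_k$. For each fixed $s$ we then have $C_{m,s}\le C_s2^k$ for all $k$ and all $m\le p_k$. Define
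$$a_k=2^{-(p_1+\dots+p_k)}.$$
This sequence does not depend on $k_0$. For every fixed $N$,
$$a_k\ge\delta_ka_{k-1},\qquad a_k\ge\delta_k^{p_k}\ge2^{-k^2},\qquad \sum_{l\ge k}\delta_l^{-N}a_l\le C_N\delta_k^{-N}a_k\xrightarrow[k\to\infty]{}0. \tag{11}$$
The last assertion holds because consecutive terms have ratio $2^{N-p_{l+1}}\to0$.

The beam is
$$b=\operatorname{Re}\big(e^{i\mu(\varphi-t)}A\big),\qquad A=\theta\sum_{m\le p_k}(i\mu)^{-m}A^m.$$
By (3), $r\ge1.2\delta_k-C\ell\ge\delta_k$ on the tube $|y|\le\ell$, and $\theta$ vanishes near its ends. So $b$ extends by zero to a smooth function supported in $\Omega_k$. We have
$$\|A\|_{C^s}\le C_s\ell^{-s},\qquad \|A-\theta A^0\|_\infty\le C\ell^{Q/2},\qquad \|b\|_{C^s}\preceq1. \tag{12}$$

In $\{r<r_0\}$, the function $Pb$ equals the *residual*
$$\operatorname{Re}\big(\theta e^{i\mu(\varphi-t)}(i\mu)^{-p_k}PA^{p_k}\big).$$
The residual is supported in $\Omega_k$, and
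$$\|\text{residual}\|_{C^s}\preceq(\mu\ell^2)^{-p_k}\le\delta_k^{5p_k}\le a_k^5. \tag{13}$$

We will use one nonstationary phase estimate. Let $\Theta=nt+\Theta_0(x)$ be a real phase defined near the support of a smooth amplitude $H$. Suppose that either

- $|n|\ge\ell^{-Q/2}$, or
- $|\nabla\Theta_0|\ge\mu^{3/4}$ and $|\nabla^2\Theta_0|\le C\mu$ for some $\mu\ge\ell^{-Q}$.

Then
$$\|He^{i\Theta}\|_{H^{-1}}\le C\ell^{Q/2}\|H\|_{C^1}. \tag{14}$$
To prove this, integrate by parts once against a test function. In the first case use $n^{-1}\partial_t$. In the second use the field $\nabla\Theta_0/|\nabla\Theta_0|^2$, whose length and divergence are $O(\mu^{-1/2})$.

## 5. The cancellation scheme

Put $\epsilon_k=a_k^3$ in Case A and $\epsilon_k=a_k^5$ in Case B. For $k>k_0$, let $\{z_j=(t_j,x_j)\}_{j\in J_k}$ be a maximal $\ell_k$-separated subset of $I\times\Lambda_k$. Then $\#J_k\le C\ell_k^{-d-1}$. Let $J_{k_0}=\emptyset$, and let $J$ be the disjoint union of the $J_k$.

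Call $\mathbf w=(w_k)_{k>k_0}$ a *correction* if each $w_k$ is smooth, symmetric and supported in $\Omega_k$, and $\|w_k\|_{H^s}\preceq\epsilon_k$ for every $s$. By (11), $w=\sum w_k$ is smooth and vanishes on $K$.

Suppose we are given smooth symmetric functions $\rho_j$, $O_k(\xi)$ and $N_k(\xi,\mathbf w)$, where $k\ge k_0$, $\xi\in[-1,1]^J$ and $\mathbf w$ is a correction. Assume the following.

**(H1)** For $j\in J_k$, $\rho_j\ge0$ is supported within $C\ell_k$ of $z_j$ in $I\times M$. Also $\|\rho_j\|_{C^s}\le C_s\ell_k^{-s}$ and $\int_{I\times M}\rho_j\ge c\ell_k^{d+1}$.

**(H2)** $O_k$ is supported in $\Omega_k$. Also $\|O_k\|_{H^{-1}}\le C\epsilon_k\ell_k^{d+3}$ and $\|O_k\|_{H^s}\preceq\epsilon_k$.

**(H3)** $N_k$ is supported in $\Omega_k$, and $\|N_k\|_{H^s}\preceq a_k\epsilon_k$ for $s\ge d+1$. The exponent depends only on $s$ and on the exponent in the $H^s$ bound for $\mathbf w$.

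**(H4)** When the exponents for $\mathbf w$ are fixed, $O_k$ and $N_k$ are continuous into $C^\infty$ under termwise convergence of $\xi$ and termwise $C^\infty$ convergence of $\mathbf w$.

**Proposition 7.** *For large $k_0$ there are $\xi$ and a correction $\mathbf w$, with exponents independent of $k_0$, such that*
$$Pw+\sum_{k\ge k_0}\Big(\epsilon_k\sum_{j\in J_k}\xi_j\rho_j+O_k+N_k\Big)=0\quad\text{in }\{r<r_0\}. \tag{15}$$

*Proof.* Let $\mathcal Y$ be the set of sequences $(Y_k)_{k\ge k_0}$ of smooth symmetric functions, with $Y_k$ supported in $\Omega_k$, such that
$$\|Y_k\|_{H^{-1}}\le\epsilon_k\ell_k^{d+2},\qquad \|Y_k\|_{H^s}\le\delta_k^{-\Gamma_s}\epsilon_k\quad(s=0,1,\dots).$$
The exponents $\Gamma_s$ are chosen below. The set $\mathcal Y$ is nonempty, convex, and compact in the product of the $C^\infty$ topologies.

*The map.* Given $Y\in\mathcal Y$, put $G_{k_0}=0$, and for $k>k_0$ put
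$$w_k=S_kY_{k-1},\qquad G_k=R_kY_{k-1}.$$
Since $\epsilon_{k-1}\le\delta_k^{-5}\epsilon_k$, estimate (8) gives
$$\|G_k\|\le C\delta_k^{-9}\epsilon_k\ell_k^{d+2}=C\delta_k\epsilon_k\ell_k^{d+1}. \tag{16}$$
Partition $I\times\Lambda_k$ into measurable cells $T_j$, $j\in J_k$, each lying within $\ell_k$ of $z_j$. Set
$$\xi_j=\frac{\int_{T_j}G_k}{\epsilon_k\int_{I\times M}\rho_j}.$$
By (16) and (H1), $|\xi_j|\le C\delta_k\le1$. By (9), $\mathbf w$ is a correction. We can therefore define
$$Y_k'=G_k-\epsilon_k\sum_{j\in J_k}\xi_j\rho_j-O_k(\xi)-N_k(\xi,\mathbf w).$$

*The cell estimate.* Let $D_j\subset I\times M$ be a product of an interval and a geodesic ball, both of radius $C\ell_k$, that contains $T_j$ and $\operatorname{supp}\rho_j$. These sets have bounded overlap.

For a symmetric test function $\psi$, let $\bar\psi_j$ be its mean with weight $\rho_j$. Poincaré's inequality and (H1) give
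$$\|\psi-\bar\psi_j\|_{L^2(D_j)}\le C\ell_k\|\nabla_{t,x}\psi\|_{L^2(D_j)}.$$
By the definition of $\xi_j$,
$$\int_{I\times M}\Big(G_k-\epsilon_k\sum_j\xi_j\rho_j\Big)\psi=\sum_j\int_{T_j}G_k(\psi-\bar\psi_j).$$
Symmetric test functions suffice to compute the $H^{-1}$ norm of a symmetric function. So Cauchy–Schwarz gives
$$\Big\|G_k-\epsilon_k\sum_j\xi_j\rho_j\Big\|_{H^{-1}}\le C\ell_k\|G_k\|\le C\delta_k\epsilon_k\ell_k^{d+2}. \tag{17}$$

*Choice of constants.* By (9), (16), (H1) and (H2),
$$\|Y_k'+N_k\|_{H^s}\le\delta_k^{-C_s}\epsilon_k.$$
Here $C_s\ge0$ depends only on $s$ and $\Gamma_{s-1}$, and $C_0$ depends on none of the $\Gamma$'s. By (9) and (H3),
$$\|N_k\|_{H^s}\le\delta_k^{-C_s'}a_k\epsilon_k\qquad(s\ge d+1),$$
where $C_s'$ also depends only on $s$ and $\Gamma_{s-1}$.

Define successively $\Gamma_s=C_s+1$ for $s\le d+1$, and $\Gamma_s=\max(C_s,C_s')+1$ for $s>d+1$. Then use (11) to take $k_0$ so large that
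$$\|N_k\|_{H^{d+1}}\le\tfrac12\epsilon_k\ell_k^{d+2}\qquad(k\ge k_0).$$
Now $Y'$ satisfies all the required $H^s$ bounds. By (17) and (H2), it also satisfies the $H^{-1}$ bound for large $k_0$. Thus $Y'\in\mathcal Y$.

*Conclusion.* The map $Y\mapsto Y'$ is continuous by (9) and (H4). The Schauder–Tychonoff theorem gives a fixed point. Summing (7) gives $Pw=\sum_{k\ge k_0}(Y_k-G_k)$ in $\{r<r_0\}$, which is (15). ∎

## 6. Proof of Theorem 1

### 6.1. A quadratic equation near the obstacle

We work in Case A. For $j\in J_k$, choose distinct integers
$$m_j\in\lambda\mathbb N\cap[\ell_k^{-Q/4},2\ell_k^{-Q/4}).$$
There are enough of them, and the ranges for different $k$ are disjoint. The frequencies $\mu_j=m_j^4$ satisfy
$$|\mu_i-\mu_j|\ge\max(\mu_i,\mu_j)^{3/4}\qquad(i\ne j\text{ in }J). \tag{18}$$

Let $b_j$ be a beam with centre $z_j$, frequency $\mu_j$ and any allowed direction. Write $\check F(t,x)=F(-t,x)$, and put
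$$B=\sum_{k>k_0}a_k\sum_{j\in J_k}(b_j+\check b_j).$$
By (13), $PB=\sum E_k$ in $\{r<r_0\}$, where $E_k$ is supported in $\Omega_k$ and $\|E_k\|_{C^s}\preceq a_k^6$.

Only beams and corrections of level at least $k$ are present in $\{r<2\delta_k\}$. There, by (11), each derivative of $B$ is $\preceq a_k$ and each derivative of $w$ is $\preceq a_k^3$.

For $j\in J_k$, define
$$\chi_j=\chi(\operatorname{dist}(x,x_j)/\ell_k),\qquad g_j=\chi_j\cos(2\mu_j\varphi_j),\qquad \rho_j=\tfrac12\chi_jA_j^0\check A_j^0.$$
The function $g_j$ is independent of time and supported in $\{\delta_k<r<2\delta_k\}$. On $\operatorname{supp}\chi_j$ we have $|\varphi_j|\le\ell_k$, and $\rho_j\ge c$ within $c\ell_k$ of $z_j$. So (H1) holds.

We claim that
$$\|g_jB^2-a_k^2\rho_j\|_{H^{-1}}\le Ca_k^2\ell_k^{2d+4}. \tag{19}$$
Expand $g_jB^2$ into exponentials. A term involving beams $i,i'$ has phase
$$\pm2\mu_j\varphi_j\pm\mu_i\varphi_i\pm\mu_{i'}\varphi_{i'}+(\pm\mu_i\pm\mu_{i'})t.$$
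If its time frequency is nonzero, then (18) shows that the first alternative for (14) holds.

Otherwise $i=i'$, and the phase is $\pm2\mu_j\varphi_j$ or $\pm2\mu_j\varphi_j\pm2\mu_i\varphi_i$. Recall that $|\nabla\varphi_i|=|\nabla\varphi_j|=1$. By (18), the second alternative for (14) holds unless $i=j$ and the phase is identically zero.

The terms with zero phase sum to $\frac12a_k^2\chi_j\operatorname{Re}(A_j\check A_j)$. By (12), this differs from $a_k^2\rho_j$ by $O(a_k^2\ell_k^{Q/2})$. By (11), (12) and (14), all the other terms together have $H^{-1}$ norm at most
$$C\ell_k^{Q/2}\Big(\sum_{l\ge k}a_l\ell_l^{-d-2}\Big)^2\le Ca_k^2\ell_k^{Q/2-2d-4}.$$
This proves (19).

Next let $v=\zeta_0(\lambda r)\Phi\cos\lambda t$, where $\zeta_0$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $Pv$ is supported in $\{1\le\lambda r\le2\}$. Since $a_{k_0}\ge2^{-k_0^2}$,
$$\|Pv\|_{H^s}\le C_s\lambda^{s+2}e^{-\lambda r_0/2}\le C_s'a_{k_0}^4.$$

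Set $O_{k_0}=0$ and $N_{k_0}=Pv$. For $k>k_0$, set
$$\sigma_k=a_k\sum_{j\in J_k}\xi_jg_j,\qquad O_k=\sigma_kB^2-a_k^3\sum_{j\in J_k}\xi_j\rho_j,\qquad N_k=E_k+\sigma_k(2Bw+w^2).$$
Summing (19) over $j$ gives the $H^{-1}$ bound in (H2). The $H^s$ bound follows from $\|\sigma_k\|_{C^s}\preceq a_k$. Since $H^s$ is an algebra for $s\ge d+1$, we have $\|N_k\|_{H^s}\preceq a_k^5$, which gives (H3). Uniform convergence of the series gives (H4).

Apply Proposition 7, and put $\sigma=\sum\sigma_k$ and $u=v+B+w$. Since $\sigma v=0$, equation (15) becomes
$$Pu+\sigma(x)u^2=0\quad\text{in }\{r<r_0\}. \tag{20}$$
The functions $u$ and $\sigma$ are smooth and vanish on $K$. Also $u=\Phi\cos\lambda t$ where $r\ge2r_0$.

Call a function *negligible* if each of its $C^s$ norms is $O(\lambda^{-N})$ for every $N$. By (11), $B+w$ and $\sigma$ are negligible.

### 6.2. The support reaches the obstacle

Fix $j\in J_k$. Let $\psi\ge0$ be a bump function of height one and radius $c\ell_k$, centred at any point above $z_j$. Integrate $u$ against $\psi e^{-i\mu_j(\varphi_j-t)}$.

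The matching exponential of $a_kb_j$ contributes at least $ca_k\ell_k^{d+1}$ in absolute value. By (14), the other exponentials in $B$ contribute $O(a_k\ell_k^{Q/2-d-3})$. The correction contributes $\preceq a_k^3$, and $v$ contributes nothing.

So the integral is nonzero. The centres accumulate at every point of $\mathbb R\times\partial K$, and hence $\mathbb R\times\partial K\subset\operatorname{supp}u$.

### 6.3. Closing the equation globally

The remaining error $Pu+\sigma u^2$ is supported in $\mathcal G'=\{r_0\le r\le2r_0\}$. There $u$ is monotone in time on a half-period. We use this to write the error as a function of $(x,u)$.

On $\mathcal G=\{r_0/2<r<3r_0\}$ we have $\|1/\Phi\|_{C^s}\le C_s\lambda^s$. So $U=u/\Phi$ differs from $\cos\lambda t$ by a negligible function. Define
$$\mathcal LU=\Phi^{-1}P(\Phi U)=\Box U+\lambda^2U-2\nabla\log\Phi\cdot\nabla U.$$
This function is negligible on $\mathcal G$ and supported in $\mathcal G'$.

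Every smooth symmetric $F$ can be written as
$$F(t,x)=\widehat F(x,\cos\lambda t),$$
with $\widehat F(x,\tau)$ smooth and supported in $|\tau|\le2$. To see this, apply Whitney's theorem on even functions [W] at $\lambda t=0$ and $\lambda t=\pi$. Then extend across $\tau=\pm1$ by Seeley's operator [S]. The construction is linear, acts at each $x$ separately, and is continuous in the $C^\infty$ topology in the variables $(\lambda t,x)$. It therefore preserves supports in $x$ and negligibility.

In particular, $U=\Upsilon(x,\cos\lambda t)$ with $\Upsilon(x,\tau)-\tau$ negligible. So $U(\cdot,x)$ has a unique zero $t_0(x)$ in $[0,\pi/\lambda]$, and $t_0-\pi/(2\lambda)$ is smooth and negligible.

We first adjust $U$ so that the final nonlinearity vanishes at zero. Put
$$\beta(x)=-\frac{\mathcal LU}{2(U_t^2-|\nabla U|^2)}\bigg|_{t=t_0(x)},\qquad \widetilde U=U+\beta U^2.$$
The denominator is $2\lambda^2$ plus a negligible function. So $\beta$ is negligible and supported in $\mathcal G'$. At $t=t_0(x)$ we have
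$$\widetilde U=0,\qquad \mathcal L\widetilde U=\mathcal LU+2\beta(U_t^2-|\nabla U|^2)=0. \tag{21}$$
Replace $u$ by $\Phi\widetilde U$ on $\mathcal G$. This changes $u$ only on $\mathcal G'$.

Write $\widetilde U=\widetilde\Upsilon(x,\cos\lambda t)$ and $\mathcal L\widetilde U=\mathcal E(x,\cos\lambda t)$, with $\widetilde\Upsilon-\tau$ and $\mathcal E$ negligible. Then $\widetilde\Upsilon(x,\cdot)$ is a diffeomorphism of $\mathbb R$. Denote its inverse by $\Sigma(x,\cdot)$. For $z\in\mathbb R$, define
$$h(x,z)=\Phi(x)\,\mathcal E\big(x,\Sigma(x,z/\Phi(x))\big)\quad(x\in\mathcal G),$$
and set $h=0$ elsewhere.

The function $h$ is smooth and compactly supported, and $Pu=h(x,u)$ on $\mathcal G$. By (21), $h(x,0)=0$. The factors $\Phi$ cancel in $\partial_zh$, so $\|\partial_zh\|_\infty\to0$ as $\lambda\to\infty$.

Finally, set
$$f(x,z)=V(x)z+\sigma(x)z^2\chi(z)-h(x,z).$$
For large $\lambda$ we have $|u|\le\frac14$ on $\operatorname{supp}\sigma$. So $u$ solves (1) everywhere. It satisfies the boundary condition because, near $\partial M$, it is a constant multiple of $\Phi_0\cos\lambda t$. Also $f(x,0)=0$, $f$ is linear for large $|z|$, and $\partial_zf=V+o(1)\ge1$. This proves Theorem 1. ∎

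## 7. Proof of Theorem 3

We work in Case B, where $\varphi=e\cdot(x-x_*)$. There is now no coefficient to adjust. Instead, four beams cross at each $z_j$, and $\xi_j$ is the relative amplitude of one of them.

**Frequencies.** Treat the indices $j$ one at a time, in order of increasing level. For $j\in J_k$, put $R=\ell_k^{-4d-5}$ and choose integers with
$$2m_1,\ m_2,\ m_3\in[R,1.1R],\qquad m_4=2m_1+m_2-m_3.$$
Set $\mu_{j,i}=\ell_k^{-Q}m_i$. These are allowed beam frequencies, and
$$2\mu_{j,1}+\mu_{j,2}-\mu_{j,3}-\mu_{j,4}=0. \tag{22}$$

We require that, up to sign, (22) gives the only nontrivial integer relations among the chosen frequencies whose coefficients have total absolute value at most $5$.

Such a choice exists. A forbidden relation involving the new frequencies uses at most four earlier ones, so there are at most $C\ell_k^{-4d-4}$ such relations. Its coefficient vector on the new frequencies is not a multiple of $(2,1,-1,-1)$, because that vector already has total absolute value $5$. The relation therefore confines $(m_1,m_2,m_3)$ to an affine plane. Each plane excludes at most $CR^2$ of at least $cR^3$ triples, and $C\ell_k^{-4d-4}R^2<cR^3$.

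**Directions.** Since $d\ge3$, there is a two-dimensional plane orthogonal to $\nabla r(x_j)$. In it, build two triangles on a common base of length $R$, with remaining sides $(2m_1,m_2)$ and $(m_3,m_4)$. This gives unit vectors with
$$2m_1e_1+m_2e_2=m_3e_3+m_4e_4,\qquad |e_1\cdot e_2|\le\tfrac34.$$

Let $b_{j,i}$ be the beam with centre $z_j$, direction $e_i$ and frequency $\mu_{j,i}$. The four phases satisfy $2\Theta_1+\Theta_2=\Theta_3+\Theta_4$ identically. Put
$$\rho_j=\tfrac{15}{4}(A_{j,1}^0)^2A_{j,2}^0A_{j,3}^0A_{j,4}^0.$$
The first two tubes meet only within $C\ell_k$ of $x_j$, so (H1) holds.

**The equation.** For $k>k_0$, define
$$B_{\ge k}=\sum_{l\ge k}a_l\sum_{j\in J_l}(b_{j,1}+b_{j,2}+b_{j,3}+\xi_jb_{j,4}),\qquad w_{\ge k}=\sum_{l\ge k}w_l,$$
and let $B=B_{\ge k_0+1}$. As before, $PB=\sum E_k$ in $\{r<r_0\}$, with $E_k$ supported in $\Omega_k$ and $\|E_k\|_{C^s}\preceq a_k^6$.

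Set $O_{k_0}=N_{k_0}=0$. For $k>k_0$, set
$$O_k=B_{\ge k}^5-B_{\ge k+1}^5-a_k^5\sum_{j\in J_k}\xi_j\rho_j,$$
$$N_k=E_k+X_k-X_{k+1},\qquad X_k=(B_{\ge k}+w_{\ge k})^5-B_{\ge k}^5.$$
Both $O_k$ and $N_k$ are supported in $\Omega_k$. For $s\ge d+1$ we have $\|X_k\|_{H^s}\preceq a_k^9$, which gives (H3). Property (H4) and the $H^s$ bound in (H2) follow from (11) and (12).

It remains to estimate $O_k$ in $H^{-1}$. Expand $B_{\ge k}^5-B_{\ge k+1}^5$ into exponentials. Each term has five factors of level at least $k$, and at least one has level exactly $k$.

Since five is odd, the frequencies in a term cannot all cancel in pairs. So the time frequency vanishes only through (22), for some $j\in J_k$, and then the whole phase vanishes. For each $j$ there are $5!/2=60$ such terms, together with their conjugates. They sum to
$$\tfrac{15}{4}a_k^5\xi_j\operatorname{Re}\big(A_{j,1}^2A_{j,2}\overline{A_{j,3}}\,\overline{A_{j,4}}\big)=a_k^5\xi_j\rho_j+O(a_k^5\ell_k^{Q/2}).$$

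In every other term the time frequency is a nonzero multiple of $\ell_k^{-Q}$. One integration by parts in $t$ gives
$$\|O_k\|_{H^{-1}}\le Ca_k^5\ell_k^{Q/2-d-1}+C\ell_k^Q\Big(\sum_{l\ge k}a_l\ell_l^{-d-2}\Big)^5\le Ca_k^5\ell_k^{3d+6}.$$
Thus (H2) holds.

Apply Proposition 7. The sums in (15) telescope, and $u=B+w$ solves $\Box u+u^5=0$ in $\{r<r_0\}$. It is smooth, time-periodic and zero on $K$.

The frequencies of level at least $k$ are distinct multiples of $\ell_k^{-Q}$. So the argument of §6.2, applied to $b_{j,1}$, gives $\mathbb R\times\partial K\subset\operatorname{supp}u$. ∎

## 8. Proof of Corollary 2

It suffices to find an obstacle $K$ whose interior satisfies GCC. Indeed, take a smooth $\gamma\ge0$ that is positive exactly on $\operatorname{int}K$, and take $f,u$ from Theorem 1. Then $u$ solves (2). It is nonzero, hence nonstationary. The pair $(u,0)$ solves the coupled system for all $\alpha,\varkappa$. The same pair defeats every coupling that vanishes when both fields vanish on $K$.

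For Euclidean domains we use a geometric result from [LLZ]. For each $d\ge3$ there are a bounded domain with analytic boundary and a finite union of mutually separated interior balls that satisfies GCC. The closures of these balls form an obstacle.

Now let $M$ be closed, and fix any $T>0$ below its injectivity radius. Take a Poisson point process on $M$ of intensity $\varepsilon^{1/2-d}$. Keep the points that have no other point within $3\varepsilon$. For small $\varepsilon$, the closed $\varepsilon$-balls about the kept points are disjoint and strictly convex.

A geodesic segment of length $T$ contains at least $cT/\varepsilon$ points $p$ that are mutually $10\varepsilon$ apart. For each such $p$, consider the event that $B(p,4\varepsilon)$ contains exactly one point of the process and that this point lies in $B(p,\varepsilon/2)$. Such a point is kept. These events are independent, and each has probability at least $c\varepsilon^{1/2}$. So all of them fail with probability at most $\exp(-cT\varepsilon^{-1/2})$.

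A family of $O(\varepsilon^{-2d})$ segments approximates every segment of length $T$ to within $\varepsilon/4$. By a union bound, with positive probability the open balls meet every segment of length $T$. ∎

## 9. Proof of Theorem 4

Theorem 1 shows that each of (a) and (b) implies (c).

**(c) implies (a).** Let $w$ be the difference of the two solutions, lifted to $\mathbb R\times\mathbb R^2$. Then $w\in H^1_{\rm loc}$ and $|\Box w|\le C|w|$. Let $\mathcal O\subset\mathbb R^2$ be the largest open set with $w=0$ on $\mathbb R\times\mathcal O$. It contains the lift of $Z$. Suppose that $\mathcal O\ne\mathbb R^2$.

We use Hörmander's theorem [H, Theorem 28.3.4] in the following form. Suppose that a level surface of a smooth function $\Psi$ is noncharacteristic at a point $p$, and that $\nabla^2\Psi>0$ on its nonzero null tangent vectors at $p$. If $w$ vanishes near $p$ on the side $\Psi>\Psi(p)$, then $w$ vanishes near $p$.

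We claim that if two closed sides of a triangle $\triangle$ lie in $\mathcal O$, then its interior does too. Otherwise there is $(t_1,x_1)\in\operatorname{supp}w$ with $x_1\in\operatorname{int}\triangle$. Choose $x_0$ so far beyond the third side that $|x_1-x_0|>|x-x_0|$ for every $x$ on that side. The function
$$\Psi=|x-x_0|^2-\tfrac12(t-t_1)^2$$
attains a positive maximum on $\operatorname{supp}w\cap(\mathbb R\times\triangle)$. The maximum point lies above $\operatorname{int}\triangle$.

Positive level surfaces of $\Psi$ are noncharacteristic, and $\nabla^2\Psi>0$ on all nonzero null vectors. Hörmander's theorem gives a contradiction, which proves the claim.

Prolonging the two sides slightly shows that the closed triangle lies in $\mathcal O$. By shortening polygonal paths, we see that every component of $\mathcal O$ is convex.

A component invariant under a nonzero lattice translation would be a strip or a half-plane. Its boundary would project to a geodesic missing $Z$, which is impossible. So each component embeds in $M$. It has finite area and, being open and convex, is bounded.

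The projections of the components are disjoint open sets covering $Z$. Finitely many of them meet $Z$, each in a compact set. Enclose each of these compact sets in the interior of a smooth convex body of positive curvature inside its component. The union of these bodies is an obstacle, contradicting (c).

**(a) implies (b).** By compactness, $\{\gamma>0\}$ satisfies GCC. So the semigroup of $\Box+\gamma\partial_t+1$ decays exponentially [RT, BLR].

The energy bounds each trajectory of (2). The map $u\mapsto f(x,u)-u$ is compact from $H^1$ to $L^2$. Duhamel's formula therefore shows that the trajectory is precompact.

Every complete solution in its $\omega$-limit set has constant energy, so $u_t=0$ on $\{\gamma>0\}$. Such a solution solves (1) and agrees on that set with all its time translates. By (a) it is stationary, and hence zero. ∎
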